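# The existence of cohomological localizations is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that ZFC, if consistent, does not decide whether every cohomology theory has a Bousfield localization, either for spectra or for spaces. All such localizations exist in $L$. In a forcing extension of $L$, one fails to exist for a theory with countable coefficients. We also disprove, in ZFC, Hovey's conjecture that every cohomological Bousfield class of spectra is homological.

## 0. Introduction

Let $\mathbb E$ be a spectrum. A spectrum or pointed space is *$\mathbb E$-acyclic* if its reduced $\mathbb E$-cohomology vanishes. An *$\mathbb E^*$-localization* of $X$ is an $\mathbb E^*$-equivalence $X\to LX$ such that $[-,LX]$ inverts all $\mathbb E^*$-equivalences.

Bousfield constructed localizations for all homology theories [B1, B2]. The corresponding problem for cohomology theories has remained open. Special cases are known in ZFC [Ho, P]. The general case was known only from large cardinals:

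- from Vopěnka's principle (Casacuberta–Scevenels–Smith [CSS]);
- from a proper class of supercompact cardinals (Bagaria–Casacuberta–Mathias–Rosický [BCMR]);
- from a proper class of $\Pi_3$-strong cardinals (Casacuberta–Gutiérrez [CG]).

In August 2026, [BCHSZ, §2] recorded the problem as open. It also recorded as open the conjectures that every cohomological Bousfield class of spectra [Ho, Conjecture 1.2], and indeed every localizing subcategory [HP, Conjecture 9.1], is a homological Bousfield class.

Following [BR], call $\kappa$ *$L_{\mu,\omega}$-compact* if every $\kappa$-complete filter extends to a $\mu$-complete ultrafilter.

**Theorem A.** *All spectra and all spaces have $\mathbb E^*$-localizations, and the $\mathbb E$-acyclic spectra are generated by a set, under either of these hypotheses:*

1. *there is an $L_{\mu,\omega}$-compact cardinal for some $\mu>(|\pi_*\mathbb E|+2)^{\aleph_0}$;*
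2. *$V=L$.*

**Theorem B.** *If ZFC is consistent, it has a model containing spectra $\mathbb E$ and $X$, with countable homotopy groups, such that neither $X$ nor the space $\Omega^\infty X$ has an $\mathbb E^*$-localization.*

Theorems A(2) and B give the independence, with no large cardinal assumption.

**Theorem C (ZFC).** *Some cohomological Bousfield class of spectra is not a homological Bousfield class.*

**Method.** The proof of Theorem A(1) uses the idea of Brooke-Taylor and Rosický [BR]. A $\kappa$-directed colimit maps into an ultraproduct of its pieces, and the ultrafilter need only be complete relative to the fixed data. In §1 we reduce localization to a compactness property of $\operatorname{Hom}$, to which this idea applies. We then prove the same property in $L$, and in §§2–6 we make it fail at arbitrarily large cardinals.

The ultrafilter argument has an analogue for radicals of abelian groups, due to Dugas [D]. Our forcing uses Shelah's method of trees of conditions [S1]. Its aim is modelled on the Eklof–Shelah theorem on precovers [ES].

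## 1. Proof of Theorem A

Let $\mathcal A$ be the category of additive contravariant functors from finite spectra to abelian groups, and put $hX=[-,X]$. By Christensen–Strickland [CS], every $hZ$ has injective dimension at most $1$, and there is a natural exact sequence
$$0\to \operatorname{Ext}^1_{\mathcal A}(h\Sigma X,hZ)\to[X,Z]\to\operatorname{Hom}_{\mathcal A}(hX,hZ)\to0.\tag{1}$$

In this section replace $\mathbb E$ by $\prod_{t\in\mathbb Z}\Sigma^t\mathbb E$. Then $C$ is acyclic if and only if $\operatorname{Hom}(hC,h\mathbb E)=0=\operatorname{Ext}^1(hC,h\mathbb E)$.

**Lemma 1.1.** *Suppose there is an infinite $\kappa$ such that, for every acyclic $C$, the functor $hC$ is a sum of subfunctors $N$ of size $\le\kappa$ with $\operatorname{Hom}(N,h\mathbb E)=0$. Then the conclusions of Theorem A hold.*

*Proof.* Let $C_0$ be a subcomplex with at most $\kappa$ cells of an acyclic CW spectrum $C$. Choose subcomplexes $C_0\subseteq C_1\subseteq\cdots$ and subfunctors $N_n$ with $\operatorname{Hom}(N_n,h\mathbb E)=0$, all of size $\le\kappa$, such that
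$$\operatorname{im}(hC_n)\subseteq N_n\subseteq\operatorname{im}(hC_{n+1})$$
and $\ker(hC_n\to hC)$ dies in $hC_{n+1}$. The union $C'$ has $hC'=\bigcup N_n\subseteq hC$. So $\operatorname{Hom}(hC',h\mathbb E)=0$, and $\operatorname{Ext}^1(hC',h\mathbb E)=0$ by the bound on injective dimension. Thus $C'$ is acyclic.

The same argument applies to an inclusion $Z\subseteq Z'$ of simplicial sets that is an $\mathbb E^*$-equivalence, using the spectra $\Sigma^\infty(W/(W\cap Z))$ for $W\subseteq Z'$.

Consequently, in both settings, every inclusion that is an $\mathbb E^*$-equivalence is a transfinite composite of pushouts of such inclusions of size $\le\kappa$. Localization at this set of maps, as in [B1, B2], is $\mathbb E^*$-localization. ∎

*Proof of A(1).* Let $\kappa$ be $L_{\mu,\omega}$-compact. We may take it regular and uncountable. Let $C$ be acyclic, $N\subseteq hC$, and $0\ne\phi:N\to h\mathbb E$.

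Suppose $\phi$ extends to a map $\phi_s$ on $N+\langle s\rangle$ for every $s\in[hC]^{<\kappa}$. As in [BR], take a $\mu$-complete ultrafilter containing all the cones $\{s:s\supseteq s_0\}$. Since $|h\mathbb E|<\mu$, the composite
$$hC\to\prod\nolimits_{\mathcal U}(N+\langle s\rangle)\to\prod\nolimits_{\mathcal U}h\mathbb E=h\mathbb E$$
extends $\phi$. This is impossible.

Adjoining one obstructing $s$ for each $\phi$ gives $N'\supseteq N$ such that every map $N'\to h\mathbb E$ kills $N$. Start from a cyclic subfunctor and iterate $\omega$ times. This verifies Lemma 1.1 with the bound $\beth_\omega(\kappa)$. ∎

*Proof of A(2).* We use the following theorem of Eklof–Trlifaj and Šaroch–Trlifaj [ET, ST].

> Assume $V=L$. Let $H$ be a module such that ${}^\perp H=\{A:\operatorname{Ext}^1(A,H)=0\}$ is closed under submodules. Then there is $\kappa$ such that every member of ${}^\perp H$ has a continuous filtration whose factors lie in ${}^\perp H$ and have size $\le\kappa$.

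To apply it, adjoin a unit to the countable ring $\bigoplus_{F,F'}[F,F']$, where $F,F'$ range over a skeleton of finite spectra. Then $\mathcal A$ is a Serre subcategory of the module category. The exact functor $A\mapsto(A1_F)_F$ to $\mathcal A$ has the exact right adjoint $N\mapsto\prod_FN(F)$. So $H=\prod_Fh\mathbb E(F)$ has injective dimension at most $1$, and on $\mathcal A$ it has the same Ext groups as $h\mathbb E$.

Let $C$ be acyclic, so that $hC$ has such a filtration. By Hill's lemma [GT, Ch. 7], each element of $hC$ lies in some $N$ of size $\le\kappa$ for which $hC/N$ also has one. Eklof's lemma [GT, 6.2] gives $\operatorname{Ext}^1(hC/N,h\mathbb E)=0$. Hence $\operatorname{Hom}(N,h\mathbb E)$ is a quotient of $\operatorname{Hom}(hC,h\mathbb E)=0$, and Lemma 1.1 applies. ∎

## 2. A long tower of modules

Let $k=\mathbb F_3$. Let $E$ be the vector space whose basis is the set of eventually zero binary sequences. Let $U_n\cong M_{2^n}(k)$ act on the first $n$ coordinates, and put $U=\bigcup U_n$. From now on, modules are left $U$-modules.

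Let $e_n$ be the projection onto the sequences starting with $n$ zeros, and put $d_n=e_n-e_{n+1}$. We need these elementary facts.

- The $d_n$ are nonzero orthogonal idempotents, and each element of $E$ is killed by almost all of them.
- $E\cong U/\bigoplus Ud_n$ is simple and faithful, $\operatorname{End}(E)=k$, and $U$ embeds in $E^\omega$.
- Each module $A$ is the sequential colimit of the projectives $U\otimes_{U_n}A$. So $U$ is hereditary, and $\operatorname{Hom}(A,N)$ and $\operatorname{Ext}^1(A,N)$ are the $\lim$ and $\lim^1$ of the tower $\operatorname{Hom}_{U_n}(A,N)$.
- $\operatorname{Ext}^1(E,E)=\operatorname{coker}(E\to\prod d_nE)$ has size $2^{\aleph_0}$.

Define $E'$ in the same way from the eventually one sequences. It is simple, $\operatorname{Hom}(E',E)=0$, and $|\operatorname{Ext}^1(E',E)|=2^{\aleph_0}$.

Call $A$ *torsion* if $\operatorname{Hom}(A,E)=0$, and *acyclic* if also $\operatorname{Ext}^1(A,E)=0$.

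### Tests

Let $\nu$ be an infinite regular cardinal. Its *labels* are the elements of $\nu\times\omega$ if $\nu>\omega$, and of $\{0\}\times\omega$ if $\nu=\omega$. Ordered lexicographically, they have type $\nu$. For $\ell=(\delta,n)$ put $d_\ell=d_n$. A set of labels is *thin* if it lies in the union of a proper initial segment and a set $\{(\delta,n):n<m\}$.

A *$\nu$-test* is a free module $T$ of rank $\le\nu$, with elements $t_\ell\in d_\ell T$ and $c_\ell\in d_\ell E$, such that:

- **(T1)** For thin $\Lambda$, the map $\bigoplus_{\ell\in\Lambda}Ud_\ell\to T$, $d_\ell\mapsto t_\ell$, is split injective.
- **(T2)** Every $u:T\to E$ satisfies $u(t_\ell)=c_\ell$ for some $\ell$.

The *standard $\omega$-test* is $T=U$, $t_n=d_n$, $c_n=0$. For uncountable $\nu$, consider the following principle.

**$(*_\nu)$** There are injections $\eta_\delta:\omega\to\nu$ and functions $c_\delta:\omega\to E$, for $\delta<\nu$, with two properties. For every $\beta<\nu$, the $\eta_\delta$ with $\delta<\beta$ admit pairwise disjoint tails. Every $u:\nu\to E$ satisfies $u\circ\eta_\delta=c_\delta$ for some $\delta$.

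**Lemma 2.1.** *If $(*_\nu)$ holds, there is a $\nu$-test.*

*Proof.* Take $T$ free on $s_\alpha,y_\delta$ for $\alpha,\delta<\nu$. Put $t_{\delta,n}=d_n(s_{\eta_\delta(n)}-y_\delta)$ and $c_{\delta,n}=d_nc_\delta(n)$. Then (T2) holds because $d_nu(y_\delta)=0$ for almost all $n$.

For (T1), we solve any thin system $u(t_\ell)=w_\ell\in d_\ell N$ in any module $N$. Use the $s_\alpha$ to solve the equations on the disjoint tails. For each $\delta$ only finitely many equations remain. Solve them using $y_\delta$ and the orthogonality of the $d_n$. ∎

For the rest of this section, assume that $\nu$-tests exist for all regular $\nu$.

Let $G=\lim_{\xi<\nu}G_\xi$ be the limit of a continuous tower of surjections, and put $G^\xi=\ker(G\to G_\xi)$. Fix a $\nu$-test, and let $K_\xi\subseteq T$ be generated by the first $\xi$ elements $t_\ell$. Call maps $g_\xi:T\to G$ *coherent* if, for $\xi<\xi'$, the maps $g_\xi$ and $g_{\xi'}$ agree on $K_\xi$ and agree modulo $G^\xi$.

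A coherent sequence can be continued at any limit $\xi\le\nu$. Indeed, it determines a map $T\to G_\xi$ and a lift of that map on $K_\xi$. For $\xi<\nu$, extend the lift over a projective complement of $K_\xi$. For $\xi=\nu$, there is nothing to lift.

**Lemma 2.2.** *Every map to $E$ from the limit of a continuous tower of surjections factors through a stage. In particular, $\operatorname{Hom}(E^J,E)=k^{(J)}$.*

*Proof.* Pass to a continuous cofinal subtower of regular length $\nu$. Suppose $\phi:G\to E$ is nonzero, hence surjective, on every $G^\xi$. Build a coherent sequence as follows. If $\ell$ is the $\xi$-th label, use (T1) to add to $g_\xi$ a map $T/K_\xi\to G^\xi$ that makes $\phi g_{\xi+1}(t_\ell)\ne c_\ell$. Then $\phi g_\nu$ contradicts (T2).

The last assertion follows by well-ordering $J$ and inducting on its order type. ∎

Define $Y_0=E'$. Let $J_\beta$ be a basis of $\operatorname{Ext}^1(Y_\beta,E)$, and let
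$$0\to E^{J_\beta}\to Y_{\beta+1}\to Y_\beta\to0$$
be the corresponding universal extension. Take inverse limits at limit ordinals.

**Proposition 2.3.** *Suppose also that there are no inaccessible cardinals. Then every $Y_\beta$ is torsion, and the cardinals $|Y_\beta|$ are unbounded.*

*Proof.* By Lemma 2.2, the connecting map $\operatorname{Hom}(E^{J_\beta},E)\to\operatorname{Ext}^1(Y_\beta,E)$ is bijective. So being torsion passes to successors. It passes to limits by the same lemma.

It remains to prove $|J_\beta|\ge|Y_\beta|$ by induction, since this gives $|Y_{\beta+1}|=2^{|J_\beta|}\ge 2^{|Y_\beta|}$. It holds at $0$. At successors, heredity gives a surjection $\operatorname{Ext}^1(Y_{\beta+1},E)\to\operatorname{Ext}^1(E,E)^{J_\beta}$.

Let $\alpha$ be a limit of cofinality $\nu$, and put $G=Y_\alpha$. The cardinal $\kappa=\sup_{\beta<\alpha}|Y_\beta|$ is a strong limit of cofinality $\nu$. Hence $\nu<\kappa$ and $|G|\le2^\kappa$. Choose a continuous cofinal subtower $(G_\xi)_{\xi<\nu}$ such that $\kappa_\xi=|G_\xi|\ge\nu$ and $G^\xi/G^{\xi+1}$ contains some $E^J$ with $|J|>2^{\kappa_\xi}$. Note that $E^J$ contains $U^{(J)}$.

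We construct maps $g_\sigma:T\to G$, for $\sigma\in\prod_{\zeta<\xi}\kappa_\zeta$ and $\xi\le\nu$, coherent along branches. Let $D_\xi$ be the sum of the images of those of length $\le\xi$. For $\xi<\nu$ it has size at most $2^{\kappa_\xi}$. For $\sigma$ of length $\xi+1$, put $g_\sigma=g_{\sigma|\xi}+f_\sigma$. Here the maps $f_\sigma:T/K_\xi\to G^\xi$ are chosen so that
$$\bigoplus\nolimits_\sigma T/K_\xi\longrightarrow G/(G^{\xi+1}+D_\xi)$$
is injective. This is possible because $T/K_\xi$ is projective and $|J|>2^{\kappa_\xi}$.

Put $D=\bigcup_{\xi<\nu}D_\xi$, so $|D|\le\kappa$. The $2^\kappa$ full branches give a map $(T/K_\nu)^{(2^\kappa)}\to G/D$. It is injective, since a nonzero element of its kernel would contradict the displayed injectivity for large $\xi$.

By (T1) and (T2), $\operatorname{Ext}^1(T/K_\nu,E)\ne0$. So heredity gives $|\operatorname{Ext}^1(G/D,E)|\ge2^{2^\kappa}$. As $|\operatorname{Hom}(D,E)|\le2^\kappa$, we get $|\operatorname{Ext}^1(G,E)|\ge2^{2^\kappa}$. ∎

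## 3. Forcing acyclic modules

**Theorem 3.1.** *Let $\theta$ be an uncountable strong limit of cofinality $\omega$. Put $\mu=\theta^+$ and $\lambda=\mu^+$. Assume GCH at $\theta,\mu,\lambda$, and that $\nu$-tests exist for all regular $\nu<\theta$. Let $Y$ be torsion with $|Y|\le\theta$.*

*Then some $(\theta+1)$-strategically closed, $\lambda$-cc poset of size $\le\lambda^+$ forces that $Y$ is a quotient of an acyclic module of size $\le\lambda$.*

We add a generic module mapping onto $Y$, and then repeatedly split those of its extensions by $E$ that are not yet split. The main work is to show that this adds no nonzero map to $E$.

### 3.1. The forcing

Let $F$ be free on $x_\alpha$ for $\alpha<\lambda$, and let $F_X$ be spanned by the generators indexed by $X$. The *cuts* are $0$, $\lambda$, and the ordinals below $\lambda$ of cofinality $\mu$.

Consider triples $\mathfrak b=(X,\rho,g)$, where $X\in[\lambda]^{\le\theta}$, $\rho_\alpha\in F_{X\cap\alpha}$ for $\alpha\in X$, and $g:F_X\to Y$ kills every $\rho_\alpha$. A *colouring* $w$ assigns to each $\alpha$ the image of $\rho_\alpha$ under some map $U\rho_\alpha\to E$. *Equation $\alpha$* is $u(\rho_\alpha)=w(\alpha)$, in an unknown homomorphism $u:F_X\to E$.

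A set $Z\subseteq X$ is *free* if, for every colouring, the equations in $Z$ can be solved with arbitrarily prescribed values on the generators outside $Z$. Solving successively gives:

**(F)** A well-ordered disjoint union of free sets is free, provided the equations of each set involve no generators of later ones.

A set $D\subseteq X$ is *strong* if $\rho_\alpha\in F_D$ for $\alpha\in D$, and $(X\setminus D)\cap[\xi,\xi')$ is free for all cuts $\xi<\xi'$. Call $\mathfrak b$ a *base* if $\emptyset$ is strong. Write $\mathfrak b'\le\mathfrak b$ if $\mathfrak b'$ extends the data of $\mathfrak b$ and $X$ is strong in $\mathfrak b'$.

By (F), strongness is transitive, and the union of a continuous decreasing chain of bases of length $<\mu$ is a base below them all. For a cut $\xi$, the restriction $\mathfrak b|\xi$ is a base and $\mathfrak b\le\mathfrak b|\xi$. A solution on a strong set extends to all of $X$.

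We define posets $\mathbb P_\gamma$ for $\gamma\le\lambda^+$, together with $\mathbb P_i$-names $\dot w_i$ for colourings of the generic system on $\lambda$. A condition $p\in\mathbb P_\gamma$ consists of a base on a set $X^p$, a set of *coordinates* $I^p\in[\gamma]^{\le\theta}$, and maps $u_i^p:F_{D_i^p}\to E$ for $i\in I^p$. We require that $D_i^p$ be strong, and that
$$p|i\Vdash\text{“$\dot w_i$ has no solution on all of $F$, and $u_i^p$ solves it on $D_i^p$”.}$$
Here $p|i$ keeps the base and the coordinates below $i$. The order is extension of the base and of the maps. A condition is *flat* if every $D_i^p$ equals $X^p$.

We use three operations. In each, the forcing requirement is inherited, by induction on $i$.

**(P) Projection.** If $q\le p|j$ in $\mathbb P_j$, then appending the coordinates $\ge j$ of $p$ to $q$ gives a common extension $q^\frown p$. So $\mathbb P_j$ is a complete subposet.

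**(A) Amalgamation.** Suppose $\xi$ is a cut, $X^q\subseteq\xi$, and the base of $q$ is below the base of $p$ restricted to $\xi$. Suppose also that $u_i^q\supseteq u_i^p|F_{D_i^p\cap\xi}$ for each common coordinate $i$. Then $p\cup q$ is a common extension. For strongness, apply (F), solving first below $\xi$ and then above it.

**(U) Unions.** Take a decreasing sequence of length $<\mu$ whose bases form a continuous chain. Its union is a lower bound, provided the resulting domains $D_i$ are strong. This is automatic for flat conditions.

**Lemma 3.2.** *Flat conditions are dense. Hence $\mathbb P_\gamma$ is $(\theta+1)$-strategically closed and adds no $\theta$-sequences.*

*Proof.* The second sentence follows from the first: play flat conditions, and take unions at limits. We prove density by induction on $\gamma$.

For $\gamma=i+1$, an $\omega$-chain gives a flat $q\le p|i$ that decides $\dot w_i$ on $X^q$. Extend $u_i^p$, if present, to a solution on $X^q$.

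Let $\gamma$ be a limit. If $I^p$ is bounded in $\gamma$, use the induction hypothesis. Otherwise take a continuous cofinal sequence $(\gamma_s)$ of length $\le\theta$. Using (P) and (U), build a continuous decreasing sequence of flat $q_s\le p|\gamma_s$ in $\mathbb P_{\gamma_s}$, and take its union. ∎

A *model* is an $\mathcal N\prec H(\chi)$, for large $\chi$, that has size $\mu$, includes $\mu$, is closed under $\theta$-sequences, and contains the iteration and the parameters under discussion. Then $\xi=\mathcal N\cap\lambda$ is a cut. Define $p|\mathcal N$ by keeping the coordinates in $\mathcal N$ and restricting all data to generators below $\xi$.

**Lemma 3.3.** *For $\gamma\in\mathcal N$ and $p\in\mathbb P_\gamma$, the restriction $p|\mathcal N$ is a condition in $\mathcal N$. If $q\in\mathcal N$ extends it, then $p\cup q$ is a common extension. Hence $\mathbb P_\gamma$ is $\lambda$-cc.*

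*Proof.* Induct on $\gamma$. Suppose $(p|i)|\mathcal N$ does not force the requirement at some $i\in I^p\cap\mathcal N$. By elementarity, some extension in $\mathcal N$ forces its negation. By induction that extension is compatible with $p|i$, a contradiction.

The second assertion is (A). It implies that every maximal antichain in $\mathcal N$ is a subset of $\mathcal N$. ∎

We can therefore choose the names so that every colouring in the final extension is some $w_i$. Let $K\subseteq F$ be generated by the generic $\rho_\alpha$, and put $A=F/K$.

By density, $g:A\to Y$ is onto, since a new generator can be added with $\rho_\alpha=0$ and any value of $g$. Every colouring has a solution in the final extension: either $w_i$ has one in $V[G_i]$, or the generic $u_i$ is one. Thus $\operatorname{Ext}^1(A,E)=0$.

Every map $A\to E$ appears at some stage $\gamma<\lambda^+$. It remains to prove
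$$\Vdash_{\mathbb P_\gamma}\operatorname{Hom}(A,E)=0\qquad(\gamma<\lambda^+).\tag{2}$$

### 3.2. Blocks

Fix $\gamma$. We will refute a nonzero map by imposing new relations. Their colours are decided only afterwards, so we prepare a condition for every possible outcome.

Let $r$ be flat. A *configuration over $r$* consists of at most $\theta$ extensions of $r$ with a common base on a set $X$, a cut $\xi<\lambda$ with $X\cap\xi=X^r$, and an element of $F_X$. Its coordinates outside $I^r$ are called *private*.

A set of configurations over $r$ is *abundant* if it has members with arbitrarily large cut whose private coordinates avoid any given set of size $\le\theta$. We use two facts.

- *Reflection.* A set $\mathcal B\in\mathcal N$ of configurations over $r$ is abundant if it has a member with cut $\mathcal N\cap\lambda$ all of whose conditions satisfy $p|\mathcal N=r$. Indeed, that member refutes every counterexample lying in $\mathcal N$.
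- *Persistence.* If $r'\le r$ is flat, then amalgamation with $r'$ turns an abundant set over $r$ into one over $r'$.

Let $J\subseteq I^r$ with $|J|<\theta$, so that $|E^J|<\theta$. A *$J$-block* is a configuration $((p_v)_{v\in E^J},a)$ such that:

- **(B1)** For every $j$, the condition $p_v|j$ depends only on $v|(J\cap j)$.
- **(B2)** For $i\in J$, the value $u_i^{p_v}(a)$ is defined and equals $v(i)$.
- **(B3)** For every colouring, the equations in $X\setminus\xi$ can be solved with arbitrarily prescribed values on $a$ and on the generators below $\xi$.

These properties are preserved under persistence.

**Lemma 3.4.** *Let $r,J$ be as above, let $y\in Y$, and let $\dot\phi$ name a map $F\to E$. For any model $\mathcal N$, there are a flat $r'\le r$ in $\mathcal N$ and a $J$-block over $r'$ with cut $\mathcal N\cap\lambda$, such that $g(a)=y$ and $p_v|\mathcal N=r'$ for all $v$. Moreover, each $p_v$ extends a flat $q_v\le r$ that decides $\phi(a)$ and has $a\in F_{X^{q_v}}$.*

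*Proof.* Let $\xi=\mathcal N\cap\lambda$. Add $a=x_\xi$ to $r$, with $\rho_\xi=0$ and $g(a)=y$. Define initial conditions $p_v$ by $u_i(a)=v(i)$ for $i\in J$ and $u_i(a)=0$ for the other $i\in I^r$.

Treat the elements $v\in E^J$ one at a time. Throughout, maintain (B1), a common base, and a common flat restriction to $\mathcal N$. To treat $v$, choose a flat $q_v\le p_v$ deciding $\phi(a)$, and replace $p_v$ by it. If $v'$ first differs from $v$ at $i$, replace $p_{v'}$ by
$$(q_v|i)^\frown\bigl(p_{v'}\cup(q_v|\mathcal N)\bigr).$$
This is legitimate by Lemma 3.3 and (P), because $X^{p_v}\cup(X^{q_v}\cap\xi)$ is strong in $X^{q_v}$.

At limits take unions. To justify this, let $(X_s)$ be the continuous chain of common bases, preceded by $\emptyset$. Every domain that occurs has the form $X_s\cup(X_{s'}\cap\xi)$ with $s\le s'$. Such sets are strong, and the unions that arise have the same form. So (U) applies.

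Finally, (B3) holds because $X^r\cup\{\xi\}$ is strong in the final base. ∎

**Lemma 3.5 (Assembly).** *Fix a $\nu$-test with $\nu<\theta$, flat conditions $q\le r$, and elements $z_\ell\in F_{X^q}$. For each label $\ell$, let $\mathcal B_\ell$ be an abundant set of $J_\ell$-blocks over $r$ with $g(a)=-g(z_\ell)$. Suppose $\{\ell:i\notin J_\ell\}$ is thin for every $i\in I^r$.*

*Then there are blocks $((p^\ell_v),a_\ell)\in\mathcal B_\ell$, indices $v_\ell$, a map $\tau:T\to F$, and a common extension of $q$ and all the $p^\ell_{v_\ell}$ that forces*
$$\tau(t_\ell)-d_\ell(a_\ell+z_\ell)\in K\quad\text{for every }\ell.\tag{3}$$

*Proof.* Choose the blocks in the order of the labels. Put the cut $\xi_\ell$ above $X^q$ and above the earlier bases. Make the sets of private coordinates disjoint from each other and from $I^q$. Write $X^\ell$ for the set underlying the base of block $\ell$.

*The base.* The ordinal $\zeta=\sup\xi_\ell$ has cofinality $\nu$, so $[\zeta,\zeta+\mu)$ contains no cut. In this interval place a basis of $T$, with $\rho=0$. This defines $\tau$. Above that basis, and in the same interval, place one index for each relation in (3). Let $g$ vanish on all new generators. Together with $X^q$ and the $X^\ell$, this defines a triple on a set $X^*$.

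We claim that $X^q$ and each $X^q\cup X^{\ell_0}$ are strong in $X^*$. Intersect the complement with an interval $[\xi,\xi')$ between cuts. If the interval misses the new indices, we get a union of mutually independent free sets, and (F) applies.

Otherwise $\xi<\zeta$. The labels with $\xi_\ell<\xi$, together with $\ell_0$, then form a thin set. First solve the required equations in the blocks with these labels. Next use (T1) to solve their new relations. For every other label, use (B3) to solve its block together with its new relation. This proves the claim, so $X^*$ carries a base below all the given ones.

*The coordinates.* Go through the coordinates of $q$ and of the blocks in increasing order. We build a continuous decreasing sequence of flat conditions below this base, and choose the values $v_\ell(i)$ as we go. On reaching $i$, we have a condition in $\mathbb P_i$ below $q|i$ and all $p^\ell_{v_\ell}|i$. The latter are already determined, by (B1).

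If $i\notin I^r$, at most one of the conditions $q,p^\ell_{v_\ell}$ has coordinate $i$, and its value there is already determined. Append it, and pass to a flat extension in $\mathbb P_{i+1}$.

If $i\in I^r$, first extend within $\mathbb P_i$ to decide $\dot w_i$ on $X^*$. Starting from $u_i^q$, construct a solution on $X^*$ in three steps.

1. If $i\notin J_\ell$, coordinate $i$ of $p^\ell_{v_\ell}$ is already determined. Extend it to a solution on $X^\ell$.
2. These labels form a thin set. Use (T1) to define the solution on $\tau(T)$ so that their new equations hold.
3. If $i\in J_\ell$, choose $v_\ell(i)$ to be a value at $a_\ell$ that solves the new equation for $\ell$. By (B2), coordinate $i$ of $p^\ell_{v_\ell}$ takes this value. Extend it to a solution on $X^\ell$.

The pieces overlap only on $F_{X^r}$, where they agree. Give the remaining generators the value $0$. Append this solution, and pass to a flat extension in $\mathbb P_{i+1}$.

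The union of the sequence is the required condition. ∎

To meet the thinness hypothesis we use the following *bookkeeping*. Build flat conditions $r_0\ge r_1\ge\cdots$ in $\omega$ rounds, each of length $<\mu$, with union $r^*$. Since $\operatorname{cf}\theta=\omega$, we can choose at the start of round $n$ a set $J_n\subseteq I^{r_n}$ of size $<\theta$, so that the $J_n$ increase to $I^{r^*}$.

### 3.3. Switches

A *$j$-switch* is a configuration $(s,s',z)$ with two conditions such that $s|j=s'|j$.

**Lemma 3.6.** *Let $j<\gamma$. Suppose a flat $r$ forces that $\phi:F\to E$ satisfies $\phi|K\in V[G_j]$ and $\phi\notin V[G_j]$. Then there are a flat $r'\le r$, values $e\ne e'$, and an abundant set of $j$-switches over $r'$ such that*
$$s\Vdash\phi(z)=e,\qquad s'\Vdash\phi(z)=e',$$
*and $u_i^s(z)$ and $u_i^{s'}(z)$ are defined for all $i\in I^r$. If $j\in I^r$, the pair $(u_j^s(z),u_j^{s'}(z))$ can be taken constant on this set.*

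*Proof.* We claim that there are a model $\mathcal N$, a flat $p\le r$ and $z\in F_{X^p}$ such that $p$ decides $\phi(z)$ but $(p|j)^\frown(p|\mathcal N)$ does not.

Suppose not. Apply Lemma 3.4, reflection and persistence with the bookkeeping above, treating every $y\in Y$ in each round. We get a flat $r^*\le r$ with the following property. For all $n$ and $y$, there is an abundant set of $J_n$-blocks over $r^*$ with $g(a)=y$ for which every $(p_v|j)^\frown r^*$ decides $\phi(a)$.

For a generic $G$ containing $r^*$, let $B$ be the set of $a\in F$ such that $q^\frown r^*$ decides $\phi(a)$ for some $q\le r^*|j$ in $G_j$. Both $B$ and $\phi|B$ lie in $V[G_j]$.

Since $E$ is countable and simple, there are $b_n\in U$ such that every nonzero $e\in E$ has $d_nb_ne\ne0$ for infinitely many $n$. Apply Lemma 3.5 with the standard $\omega$-test and $z_n=b_nz$. By density, for every $z\in F$ there are $x\in F$ and $a_n\in B$ with
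$$k_n:=d_n(x-a_n-b_nz)\in K\quad\text{for all }n.$$
These sequences lie in $V$, by Lemma 3.2. Now $\phi(z)$ is the unique $e\in E$ such that $\phi(k_n)+d_n(\phi(a_n)+b_ne)=0$ for almost all $n$. Thus $\phi\in V[G_j]$, a contradiction. This proves the claim.

Let $p\Vdash\phi(z)=e$. Choose a flat $s'\le(p|j)^\frown(p|\mathcal N)$ forcing a different value $e'$. Put
$$r'=s'|\mathcal N,\qquad s=(s'|j)^\frown(p\cup r').$$
As in Lemma 3.4, $s$ is a condition and $s|\mathcal N=r'$. Reflection finishes the proof. ∎

### 3.4. Proof of (2)

Let $\gamma$ be the least counterexample, and let $p^*$ force that $f:F\to E$ is nonzero and kills $K$. Then $p^*$ forces $f\notin V[G_j]$ for each $j<\gamma$. If $\gamma=j+1$, we may therefore assume $j\in I^{p^*}$.

**Claim.** *Let $r\le p^*$ be flat, and let $J\subseteq I^r$ have size $<\theta$. If $\gamma$ is a limit, suppose $J$ is bounded in $\gamma$. Let $n<\omega$ and $c\in d_nE$. Then over some flat $r'\le r$ there is an abundant set of $J$-blocks with $g(a)=0$ and $p_v\Vdash d_nf(a)\ne c$ for all $v$.*

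*Proof.* Suppose first that $\gamma=0$, so $J=\emptyset$. The module $Y$ remains torsion, so $f$ does not vanish on $\ker g$. Extend $r$ so that, for some $z\in F_{X^r}$ with $g(z)=0$, it decides $f(z)$ and forces $d_nf(z)\ne0$. Lemma 3.4 and reflection give abundant blocks with $g(a)=0$ that decide $f(a)$. In each of them, either $a$ or $a+z$ works.

Now let $\gamma>0$. We first find $j$ with $J\subseteq j+1$, and an abundant set of $j$-switches deciding $f(z)$, such that
$$\text{the two values of }f(z)\text{ differ, and }u_i^s(z)=u_i^{s'}(z)\text{ for all }i\in J.\tag{4}$$
If $\gamma$ is a limit, choose $j$ above $J$ and apply Lemma 3.6 to $f$.

If $\gamma=j+1$, Lemma 3.6 gives switches for which the differences in $(u_j(z),f(z))$ are a fixed pair $(\Delta_1,\Delta_2)$ with $\Delta_2\ne0$. There are two cases.

- Suppose $\Delta_2\notin k\Delta_1$. The Jacobson density theorem gives $b\in U$ with $b\Delta_1=0\ne b\Delta_2$. Replace $z$ by $bz$.
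- Suppose $\Delta_2=\epsilon\Delta_1$ with $\epsilon\in k^\times$. The restriction of $\phi=f-\epsilon u_j$ to $K$ lies in $V[G_j]$. But $\phi\notin V[G_j]$, because $-\epsilon^{-1}\phi$ solves $w_j$. A second application of Lemma 3.6 gives switches with differences $(\Delta_1',\Delta_2')$, where $\Delta_2'\ne\epsilon\Delta_1'$. Choose $b$ with $b\Delta_1=-\Delta_1'$. Using abundance and (A), combine one switch of each kind into $(s_1\cup s_2,\ s_1'\cup s_2',\ bz_1+z_2)$. Its differences are $(0,\Delta_2'-\epsilon\Delta_1')$.

This gives (4). Multiplying $z$ by an element of $U$, we may assume that the two values of $d_nf(z)$ differ.

Extend the root further so that, for every $y\in Y$, the $J$-blocks with $g(a)=y$ that decide $f(a)$ are abundant. Take a switch $(s,s',z)$. Above it, take such a block $((p_v),a)$ with $g(a)=-g(z)$ and disjoint private coordinates. Put $v_0(i)=u_i^s(z)$ for $i\in J$.

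Form a new block with element $a+z$. Its $v$-th condition is $p_{v-v_0}\cup s$ or $p_{v-v_0}\cup s'$, chosen to force $d_nf(a+z)\ne c$. Property (B1) holds because $s|j=s'|j$ and $J\subseteq j+1$. Property (B2) follows from (4). For (B3), solve the equations of the switch first. These new blocks are abundant. ∎

Now apply the Claim with the bookkeeping. Choose the test and the sets $J_\ell$ as follows, where $(\gamma_\delta)$ is an increasing cofinal sequence in $\gamma$.

- If $\omega<\operatorname{cf}\gamma=\nu<\theta$, use a $\nu$-test and $J_{(\delta,n)}=J_n\cap\gamma_\delta$.
- If $\operatorname{cf}\gamma=\omega$, use the standard $\omega$-test and $J_{(0,n)}=J_n\cap\gamma_n$.
- Otherwise $\gamma$ is zero, a successor, or of cofinality $>\theta$. Use the standard $\omega$-test and $J_{(0,n)}=J_n$.

In round $n$, treat all labels $\ell=(\delta,n)$, with $c=c_\ell$. For each $i\in I^{r^*}$, the set $\{\ell:i\notin J_\ell\}$ is thin. Lemma 3.5, with all $z_\ell=0$, gives a condition forcing
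$$f\tau(t_\ell)=d_\ell f(a_\ell)\ne c_\ell\quad\text{for all }\ell.$$
But $f\tau\in V$ by Lemma 3.2, which contradicts (T2). This proves (2) and Theorem 3.1. ∎

## 4. The model

**Lemma 4.1.** *If $\square_\kappa$ holds and $2^\kappa=\kappa^+$, then $(*_{\kappa^+})$ holds. If $\square_\mu$ holds in Theorem 3.1, then $(*_\lambda)$ holds in the resulting extension.*

*Proof.* Suppose $\operatorname{cf}\kappa=\omega$. There is a sequence of $\kappa^+$ countably infinite subsets of $\kappa$ in which every proper initial segment admits disjoint tails. For $\kappa=\omega$, use an almost disjoint family. For $\kappa>\omega$, this is the principle $\mathrm{ADS}_\kappa$, which follows from $\square_\kappa$ [CFM]. Enumerate $E^\kappa$ as $(u_\delta)_{\delta<\kappa^+}$ and put $c_\delta=u_\delta\circ\eta_\delta$.

Suppose $\operatorname{cf}\kappa>\omega$. Square gives a nonreflecting stationary set $S\subseteq\kappa^+$ of ordinals of cofinality $\omega$. By the usual induction along clubs missing $S$, every ladder system on $S$ admits disjoint tails on proper initial segments. Shelah's theorem [S2] gives $\diamondsuit(S)$, since $2^\kappa=\kappa^+$ and $\operatorname{cf}\kappa\ne\omega$. So we can choose ladders $\eta_\delta$ and constants $c_\delta$ with this property: for every unbounded $Z\subseteq\kappa^+$ and every $e\in E$, some $\delta$ has $\operatorname{ran}\eta_\delta\subseteq Z$ and $c_\delta=e$. This implies $(*_{\kappa^+})$.

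For $\kappa=\mu$, we show that this witness survives the forcing. Let $p\Vdash\dot u:\lambda\to E$. For each nonzero cut $\alpha<\lambda$, choose a flat $p_\alpha\le p$ deciding $\dot u(\alpha)$. Fodor's lemma, the $\Delta$-system lemma and $\mu^\theta=\mu$ give an unbounded set $Z$ on which:

- the decided value is a constant $e$;
- the coordinate sets form a $\Delta$-system;
- the restrictions below $\alpha$ of the base and of the common coordinates are constant;
- $X^{p_\alpha}\subseteq\alpha'$ whenever $\alpha<\alpha'$.

By (A) and (U), the conditions along any increasing $\omega$-sequence from $Z$ have a common extension. Apply this to a ladder in $Z$ with $c_\delta=e$. ∎

**Proposition 4.2.** *If ZFC is consistent, it has a model in which there are no inaccessible cardinals, $\nu$-tests exist for all regular $\nu$, and every torsion module is a quotient of an acyclic module.*

*Proof.* Start with a model of $V=L$ without inaccessibles. Put $\theta_\beta=\aleph_{\omega\cdot(\beta+1)}$. Iterate through the ordinals, taking inverse limits at limit stages. At stage $\beta$, use Theorem 3.1 for $\theta_\beta$, with $Y$ the direct sum of representatives of all torsion modules of size $<\theta_\beta$.

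The iteration before stage $\beta$ has a dense subset of size $<\theta_\beta$. The tail is $(\theta_\beta+1)$-strategically closed. By the standard factorization argument for class iterations, the extension satisfies ZFC.

Each iterand preserves cofinalities, and preserves GCH except possibly at $\theta_\beta^+$. At a limit stage $\beta$, the cardinal $\kappa=\sup_{\beta'<\beta}\theta_{\beta'}$ is singular, and the iteration has a dense subset of size at most $\kappa^+$. Every sequence of length $<\kappa$ is added by a proper initial segment. Hence $\kappa^+$ is preserved and $2^\kappa=\kappa^{\operatorname{cf}\kappa}=\kappa^+$. Larger cardinals, and GCH at them, are preserved by counting names.

Thus all cardinals are preserved, and so are the square sequences of $L$. Every uncountable regular cardinal is a successor. Lemma 4.1 now gives $(*_\nu)$ for all such $\nu$, at every stage and in the final model. This also verifies the hypotheses of Theorem 3.1 inductively.

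Every module of size $<\theta_\beta$ in the final model has a copy before stage $\beta$, with the same maps to $E$. The acyclic module added at stage $\beta$ stays acyclic, because later stages add no subsets of $\theta_\beta^{++}$. ∎

## 5. From modules to spaces

This section is in ZFC. We use Lee's theorem that a simply connected space with finitely many nonzero homotopy groups, all finite, has trivial reduced stable cohomotopy in every degree. See [Y, Corollary 1.4.1]. It follows that a map with such a fibre is a $W^*$-equivalence for every finite spectrum $W$.

For a spectrum $P$ and a $k$-vector space $V$, let $P[V]$ be the smash product of $P$ with the Moore spectrum of $V$. Since $3$ is odd, this is an additive functor of $V$ in the homotopy category. For finite $F$ we have $[F,P[V]]=[F,P[k]]\otimes V$.

An *$s$-operation* from $X$ to $W$ is a natural map of sets $[\Sigma^\infty T,X]\to[\Sigma^\infty T,W]$, where $T$ ranges over finite pointed CW complexes of dimension $\le s$. These operations form a group $\operatorname{Op}_s(X,W)$. We need two facts.

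**(O1)** *If $W=\Sigma^tP[V]$ with $P$ finite, the towers $\operatorname{Op}_s(X,W)$ and $\widetilde W^0(\operatorname{sk}_s\Omega^\infty X)$ are pro-isomorphic.*

A class on the $(s+1)$-skeleton defines an $s$-operation. An $s$-operation defines compatible classes on the finite subcomplexes of the $s$-skeleton. These determine a unique class on that skeleton. Indeed, taking limits over finite subcomplexes $T'\subseteq T$ gives
$$\lim\widetilde W^*(T')=\operatorname{Hom}_k\bigl(\operatorname{colim}\,[\Sigma^\infty T',\Sigma^{t+*}P[k]]^\vee,\,V\bigr).$$
This is a cohomology theory satisfying the wedge axiom, so it equals $\widetilde W^*(T)$. The two constructions interleave the towers.

**(O2)** *An $s$-operation on a finite sum of connected spectra is zero if it vanishes whenever at most $s$ arguments are nonzero.*

This follows from the stable splitting of a product of spaces into smash products. The splitting restricts to skeleta, and a smash product of more than $s$ connected complexes can be taken to have trivial $s$-skeleton.

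**Lemma 5.1.** *Let $P$ be a finite $2$-connected spectrum, and let $s\ge1$ and $n\ge0$. There are $s'>s$ and a finite spectrum $P'$, obtained from $P\vee P$ by attaching cells of dimension $>s+n+1$, with the following property.*

*For $|t|\le n$ and all $V,V'$, every $f\in\operatorname{Op}_{s'}(P'[V],\Sigma^tP'[V'])$ restricts in dimensions $\le s$ to $f_0\times f_0$, for an additive $f_0\in\operatorname{Op}_s(P[V],\Sigma^tP[V'])$.*

*Proof.* Let $\iota_1,\iota_2,\iota_3:P\to Z_0=P\vee P$ be the two inclusions and the diagonal. Put $\sigma_0=s$ and $V_0=k^s$. We define $Z_j$ and $\sigma_j$ for $j=1,2,3$.

Let $W_j$ be the cofibre of $\iota_j:P\to Z_{j-1}$. Put $d=\sigma_{j-1}+n+2$ and $\widetilde P=\tau_{\ge d}P$. By Lee's theorem,
$$\Omega^\infty(Z_0\vee\widetilde P)[V_0]\longrightarrow\Omega^\infty(Z_0\vee P)[V_0]$$
is a $W_j[k]^*$-equivalence. Both spaces have finite type, so the towers in (O1) consist of finite groups. The tower of kernels has zero limit and is therefore pro-zero.

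Hence there is $\sigma_j\ge d$ with this property for $|t|\le n$: any $\sigma_j$-operation from $(Z_0\vee P)[V_0]$ to $\Sigma^tW_j[k]$ that vanishes on $(Z_0\vee\widetilde P)[V_0]$ vanishes in dimensions $\le s$. Give $\widetilde P$ a finite type cell structure starting in dimension $d$, and let $Z_j$ be the cofibre of
$$\operatorname{sk}_{\sigma_j+1}\widetilde P\to P\xrightarrow{\iota_j}Z_{j-1}.$$
There is an induced map $\pi_j:Z_j\to W_j$. Finally put $P'=Z_3$ and $s'=\sigma_3$.

To verify the property, we may take $V'=k$ by projecting to coordinates. First let $V=V_0$. In dimensions $\le\sigma_j$ we may replace $P'$ by $Z_j$. Consider the operation
$$(a,b)\longmapsto\pi_j\bigl(f(a+\iota_jb)-f(a)\bigr)$$
on $(Z_0\vee P)[V]$. It vanishes when $b$ lifts to $\widetilde P[V]$, since then $\iota_jb=0$ in $Z_j[V]$. So it vanishes in dimensions $\le s$. By (O2), the same holds for all finite-dimensional $V$. It then holds for all $V$, because the complexes $T$ are finite.

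In dimensions $\le s$, the maps $\pi_1,\pi_2,\pi_3$ are the two projections from $P\vee P$ and their difference. Thus $f(a_1,a_2)=(f_1(a_1),f_2(a_2))$, and
$$f_1(a_1+b)-f_2(a_2+b)=f_1(a_1)-f_2(a_2).$$
Operations preserve zero. Taking $a_1=a_2=0$ gives $f_1=f_2$, and taking $a_2=0$ gives additivity. ∎

Start with $P_0=S^3$ and $s_0=3$. Obtain $(P_{n+1},s_{n+1})$ by applying the lemma to $(P_n,s_n,n)$.

For a module $N$, put $N_n=e_nN$. Matrix units give natural isomorphisms $N_n\cong N_{n+1}\oplus N_{n+1}$. Let $M(N)$ be the telescope of the maps
$$P_n[N_n]\cong(P_n\vee P_n)[N_{n+1}]\longrightarrow P_{n+1}[N_{n+1}].$$

Put $m(N)=hM(N)\in\mathcal A$. For each finite $F$ we have $m(N)(F)=[F,P_n[k]]\otimes N_n$, for some $n$ depending only on $F$. The first factor is finite-dimensional. Hence **$m$ is an exact functor that preserves all limits**, and $m(N)(S^3)=N$. By (1), every map $m(A)\to m(N)$ is induced by a map of spectra.

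**Proposition 5.2.** *If $\operatorname{Hom}(A,N)=0=\operatorname{Ext}^1(A,N)$, then the space $\Omega^\infty M(A)$ is $M(N)$-acyclic.*

*Proof.* Fix $t$. By connectivity and (O1), the tower of degree $t$ cohomology groups of the skeleta is pro-isomorphic to
$$O_n=\operatorname{Op}_{s_n}(P_n[A_n],\Sigma^tP_n[N_n])\qquad(n\ge|t|).$$
By the Milnor sequence, it suffices to show that $\lim O_n=0=\lim^1O_n$.

Let $H_n$ be the finite vector space of additive $s_n$-operations from $P_n[k]$ to $\Sigma^tP_n[k]$. Put $L_n=\operatorname{Hom}_k(A_n,N_n)=\operatorname{Hom}_{U_n}(A,N)$. The additive operations in $O_n$ form $H_n\otimes L_n$. Here we use that an operation on $P_n[k]$ is determined by its value on one finite complex, and so involves only finitely many coordinates of $N_n$.

By Lemma 5.1, the map $O_{n+1}\to O_n$ lands in $H_n\otimes L_n$. The same lemma with $V=V'=k$ gives linear maps $H_{n+1}\to H_n$, $f\mapsto f_0$. On additive operations the transition map is $f\otimes\phi\mapsto f_0\otimes(\phi\oplus\phi)$. So $O$ is pro-isomorphic to the tensor product of the towers $H$ and $L$.

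Replace $H$ by its tower of stable images. That tower is a product of towers that are zero up to some index and constant afterwards, with finitely many nonzero factors at each level. Thus $H\otimes L$ is pro-isomorphic to a product of truncations of $L$. By hypothesis, $\lim L=0=\lim^1L$. ∎

## 6. Proofs of Theorems B and C

*Proof of Theorem B.* Work in the model of Proposition 4.2. Put $\mathbb E=M(E)$ and $X=M(E')=M(Y_0)$. Both have countable homotopy groups.

Suppose one of the two localizations exists. Then there is an acyclic spectrum $C$ with a map $C\to X$ through which every map $\Sigma^\infty B\to X$ factors, for every acyclic space $B$. In the stable case, take the fibre of $X\to LX$. In the unstable case, put $Z=\Omega^\infty X$ and take the fibre of $\Sigma^\infty Z\to\Sigma^\infty LZ$, mapping to $X$ by the counit. This works because every map $B\to LZ$ is null.

For any acyclic spectrum $C'$, sequence (1) gives $\operatorname{Hom}(hC',mE)=0=\operatorname{Ext}^1(hC',mE)$. The same holds with $mE$ replaced by any of its powers. Since $m$ is exact and preserves limits, induction on $\alpha$ shows that
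$$\operatorname{Hom}(hC',mY_\alpha)\longrightarrow\operatorname{Hom}(hC',mY_0)\quad\text{is bijective.}\tag{5}$$
In particular, $hC\to mY_0$ lifts to a map $\psi_\alpha:hC\to mY_\alpha$.

By Propositions 2.3 and 4.2, there is a surjection $A\to Y_\alpha$ with $A$ acyclic. The space $B=\Omega^\infty M(A)$ is acyclic by Proposition 5.2. The composite
$$\Sigma^\infty B\to M(A)\to M(Y_\alpha)$$
is surjective on $\pi_3$, and its further composite to $X$ factors through $C$. By the uniqueness in (5), the induced map $h\Sigma^\infty B\to mY_\alpha$ factors through $\psi_\alpha$.

Hence $\pi_3C$ surjects onto $Y_\alpha$ for every ordinal $\alpha$. This contradicts Proposition 2.3. ∎

*Proof of Theorem C.* Take a nonsplit extension $0\to E\to A\to E'\to0$. Then $A$ is finitely generated, $\operatorname{End}(A)=k$, and $\operatorname{Hom}(A,E)=0$.

Build a continuous chain $(N^\alpha)_{\alpha<\omega_1}$, starting from $N^0=E$, by universal extensions
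$$0\to N^\alpha\to N^{\alpha+1}\to A^{(J)}\to0,$$
where $J$ is a basis of $\operatorname{Ext}^1(A,N^\alpha)$. The connecting maps for $\operatorname{Hom}(A,-)$ are bijective. So $\operatorname{Hom}(A,N^\alpha)=0$ throughout, and each class in $\operatorname{Ext}^1(A,N^\alpha)$ dies at the next stage. As $A$ and $U$ are countable, the union $N$ satisfies $\operatorname{Hom}(A,N)=0=\operatorname{Ext}^1(A,N)$.

By Proposition 5.2, $\Sigma^\infty\Omega^\infty M(A)$ is $M(N)$-acyclic. Snaith's splitting shows that every $(\Sigma^\infty\Omega^\infty)^{n+1}M(A)$ is acyclic too. These are the terms of the standard simplicial resolution of the connective spectrum $M(A)$. So $M(A)$ is acyclic. But $M(E)$ is not acyclic, since $E\subseteq N$ gives a nonzero map $M(E)\to M(N)$.

Finally, $m(E)\to m(A)$ is injective, so $M(E)\to M(A)$ is injective in every homology theory. Any homological Bousfield class containing $M(A)$ therefore contains $M(E)$. So the cohomological Bousfield class of $M(N)$ is not homological. ∎

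## References

- [B1] A. K. Bousfield, *The localization of spaces with respect to homology*, Topology 14 (1975).
- [B2] A. K. Bousfield, *The localization of spectra with respect to homology*, Topology 18 (1979).
- [BCHSZ] T. Barthel, N. Castellana, D. Heard, B. Sanders, C. Zou, *Local Bousfield classes via homological support*, arXiv:2608.26876.
- [BCMR] J. Bagaria, C. Casacuberta, A. R. D. Mathias, J. Rosický, *Definable orthogonality classes in accessible categories are small*, J. Eur. Math. Soc. 17 (2015).
- [BR] A. Brooke-Taylor, J. Rosický, *Accessible images revisited*, Proc. Amer. Math. Soc. 145 (2017).
- [CFM] J. Cummings, M. Foreman, M. Magidor, *Squares, scales and stationary reflection*, J. Math. Log. 1 (2001).
- [CG] C. Casacuberta, J. J. Gutiérrez, *Homotopy reflectivity is equivalent to the weak Vopěnka principle*, arXiv:2410.21244.
- [CS] J. D. Christensen, N. P. Strickland, *Phantom maps and homology theories*, Topology 37 (1998).
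- [CSS] C. Casacuberta, D. Scevenels, J. H. Smith, *Implications of large-cardinal principles in homotopical localization*, Adv. Math. 197 (2005).
- [D] M. Dugas, *On reduced products of abelian groups*, Rend. Sem. Mat. Univ. Padova 73 (1985).
- [ES] P. C. Eklof, S. Shelah, *On the existence of precovers*, Illinois J. Math. 47 (2003).
- [ET] P. C. Eklof, J. Trlifaj, *Covers induced by Ext*, J. Algebra 231 (2000).
- [GT] R. Göbel, J. Trlifaj, *Approximations and Endomorphism Algebras of Modules*, 2nd ed., de Gruyter, 2012.
- [Ho] M. Hovey, *Cohomological Bousfield classes*, J. Pure Appl. Algebra 103 (1995).
- [HP] M. Hovey, J. H. Palmieri, *The structure of the Bousfield lattice*, Contemp. Math. 239 (1999).
- [P] A. J. Przeździecki, *Homotopical localizations at a space*, arXiv:math/0205192.
- [S1] S. Shelah, *Whitehead groups may be not free, even assuming CH, I*, Israel J. Math. 28 (1977).
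- [S2] S. Shelah, *Diamonds*, Proc. Amer. Math. Soc. 138 (2010).
- [ST] J. Šaroch, J. Trlifaj, *Completeness of cotorsion pairs*, Forum Math. 19 (2007).
- [Y] A. Yuan, *The sphere of semiadditive height 1*, arXiv:2208.12844.
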